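# Separating words with subpolynomially many states

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that any two distinct words of length at most $n$ can be separated by a deterministic finite automaton with $n^{O(1/\log\log n)}$ states. The best previous bound was $n^{1/4+o(1)}$. It follows that identities in full transformation semigroups have superpolynomial length. The proof builds an alignment procedure for automata and applies it recursively, with one position counter shared by all levels.

## 1. Introduction

Let $\operatorname{sep}(n)$ be the least $s$ such that, for any two distinct words of length at most $n$, some deterministic finite automaton (DFA) with at most $s$ states accepts exactly one of them.

Goralčík and Koubek [GK] posed the problem of estimating $\operatorname{sep}(n)$ in 1986. The known upper bounds are as follows.

| Bound | Source |
|---|---|
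| $o(n)$ | Goralčík and Koubek [GK] |
| $O(n^{2/5}\log^{3/5}n)$ | Robson [Ro] |
| $O(n^{1/3}\log^7n)$ | Chase [Ch]; see Xu [Xu] for an elementary approach |
| $O(n^{1/3}\log^2n)$ | Kazana [Ka] |
| $n^{1/4+o(1)}$ | announced in the December 2026 preprint [Pre] |

The lower bound $\Omega(\log n)$ of [GK] was slightly improved in [BKSS], and a superlogarithmic lower bound was announced in [HHKK]. Bathie [Ba] proved a polylogarithmic upper bound when one word is random. It remained open whether $\operatorname{sep}(n)$ grows like a power of $n$. We show that it does not.

**Theorem 1.** $\operatorname{sep}(n)\le n^{O(1/\log\log n)}$.

Words of different lengths are separated by counting modulo a prime of size $O(\log n)$. Larger alphabets reduce to $\{0,1\}$ by identifying letters. So Theorem 1 follows from this stronger statement.

**Theorem 2.** For every $x\in\{0,1\}^n$ and every index $o$, there is a list of $O(\log n)$ DFAs, each with $n^{O(1/\log\log n)}$ states and each accepting $x$, such that every $y\in\{0,1\}^n$ with $y_o\ne x_o$ is rejected by at least half of them.

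The two sides of an identity in the semigroup of all maps on $s$ points cannot be separated with $s$ states. This gives:

**Corollary 3.** Every nontrivial identity in the full transformation semigroup on $s$ points has length $s^{\Omega(\log\log s)}$.

We do not determine whether $\operatorname{sep}(n)$ is polylogarithmic.

### The method

Rubinstein [Ru], building on Holden, Pemantle, Peres and Zhai [HPPZ], reduces trace reconstruction of a long random string to short worst-case instances. A coarse alignment and a fine alignment locate the relevant part of the input. A solver for short instances, which must tolerate adversarial false samples, then recovers one bit. Our proof has a similar architecture. In our setting the alignment can itself be built from the short-instance solver, so the construction can be iterated.

As in Robson's work [Ro], a counter modulo a suitable prime $Q$ singles out one occurrence of a rare pattern. A new counter at each level would cost more than it gains, so all levels share one. This creates an obstacle: the false alarms of the lower levels depend on $Q$, so we cannot choose $Q$ to avoid them.

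Lemma 9 removes the obstacle. Repeated checks modulo small primes ensure that every alarm is accompanied by a true match of a sparse pattern in the text. The set of such matches does not depend on $Q$. Section 5 handles periodic stretches, and Section 6 shows that suitable rare patterns exist.

Apart from elementary estimates on primes, we use two classical facts [Lo].

- **Fine–Wilf.** A word of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$.
- **Thue.** There is an infinite binary word with no nonempty factor $www$.

## 2. Words

### Parameters

Logarithms are to base 2. Let $\gamma\in(0,1]$ be an absolute constant, fixed in Section 7, and let $n$ be large. Put

$$a=\lfloor\gamma\log\log n\rfloor,\quad K=\lceil n^{1/a}\rceil,\quad L=K^2,\quad B=K^4,\quad N=n^2.$$

The scales are $\tau_0=0$ and $\tau_b=K^b$ for $1\le b\le a$. We also need the following much smaller quantities:

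$$\nu=\lceil\log N\rceil+2,\quad h=2^{a+1},\quad \lambda=a\nu+1,\quad k=2\lambda\nu,$$

$$H=(2\nu)^a,\quad G=H(h+4)+1,\quad m=4khG,\quad Z=m^a.$$

Each is at most $Z$, and $\log Z=O((\log\log n)^3)$. Hence **every fixed power of $Z$ is at most $K$** for large $n$. We use this without comment.

Let $\mathcal P$ be the set of the first $2\nu$ primes. They are all at most $Z$. A nonzero integer of absolute value at most $N$ has fewer than $\nu$ prime factors, so fewer than half of the primes in $\mathcal P$ divide it.

### Pieces

Fix $x\in\{0,1\}^n$. Let $X=X_1X_2\cdots$ be $x$ followed by an infinite cube-free word. Then $X$ is not eventually periodic.

A *position* $t\ge0$ is the moment after $t$ letters have been read. The interval $[s,t]$ has length $t-s$ and carries the word $X(s,t]=X_{s+1}\cdots X_t$. Intervals are *non-overlapping* if they share at most an endpoint. A word $w$ *occurs at* $t$ if $X(t,t+|w|]=w$. We write $\operatorname{per}(w)$ for the least period of a nonempty word, so $\operatorname{per}(w)\le|w|$.

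A *$b$-piece* is an interval that has length at most 1 or least period at most $\tau_b$. Subintervals of $b$-pieces are $b$-pieces. Let $c_b(s,t)$ be the least number of $b$-pieces into which $[s,t]$ can be cut, with $c_b(s,s)=0$. This quantity is monotone under inclusion and subadditive. It changes by at most 1 when an endpoint moves by 1, and

$$c_{b+1}(s,t)\le c_b(s,t)\le\lceil (t-s)/K^b\rceil .$$

Fine–Wilf has the following consequence.

**(FW)** If $\operatorname{per}(w)=p\le\sigma$, then every factor of $w$ of length at least $2\sigma$ has least period $p$.

Indeed, a smaller period of the factor would give it a period properly dividing $p$, and that period would extend to $w$. In particular, if $\tau_b<p\le\tau_{b+1}$, every $b$-piece inside $w$ has length less than $2\tau_{b+1}$.

### Terminal occurrences

Let $|w|=2\sigma$. An occurrence of $w$ at $t$ is *terminal* if $w$ has no occurrence at a position in $(t,t+\sigma]$. Terminal occurrences are more than $\sigma$ apart. Every position is a terminal occurrence of the empty word.

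**Lemma 4.** Let $|w|=2\sigma>0$ and $p=\operatorname{per}(w)$.

1. Distinct occurrences of $w$ are at least $p$ apart.
2. If $t$ is a nonterminal occurrence and $t'$ is the next terminal one, then $p\le\sigma$ and $X(t,t'+2\sigma]$ has period $p$.
3. If $t$ is terminal, then $X(t,t+3\sigma]$ has no period at most $\sigma$. Moreover, there is an offset $d\in[1,3\sigma]$ with $X_{t+d}\ne X_{u+d}$ for every nonterminal occurrence $u$.

*Proof.* The distance between overlapping occurrences is a period of $w$. This gives (1).

A nonterminal occurrence $u$ overlaps a later one in at least $\sigma\ge p$ letters. So $X(u,u+2\sigma+p]$ has period $p$, and $w$ occurs at $u+p$. Iterating gives (2).

In (3), a period at most $\sigma$ would contradict terminality. If nonterminal occurrences exist, let $d$ be the first offset after $t$ at which period $p$ fails. Then $d\le2\sigma+p$, and the previous paragraph shows that $d$ works. ∎

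### Stops

An automaton cannot halt at a prescribed position deep inside a periodic stretch. We therefore restrict where it is asked to halt.

Every position is a *$0$-stop*. A $b$-stop $e$ is a *$(b+1)$-stop* unless $e\ge(2h+3)\tau_{b+1}$ and the word of length $(2h+3)\tau_{b+1}$ ending at $e$ has least period in $(\tau_b,\tau_{b+1}]$. Let $\operatorname{next}_b(o)$ be the least $b$-stop that is at least $o$.

**Lemma 5.** For $b\le a$, $\operatorname{next}_b(o)$ exists and $c_b(o,\operatorname{next}_b(o))\le2^{b+1}-2\le h$.

*Proof.* The case $b=0$ is trivial. Assume the claim for $b$, and put $\sigma=\tau_{b+1}$ and $e=\operatorname{next}_b(o)$. If $e$ is a $(b+1)$-stop, we are done.

Otherwise let $p$ be the least period that disqualifies $e$. Let $z>e$ be the first index with $X_z\ne X_{z-p}$, and let $e'=\operatorname{next}_b(z)$. Then $c_{b+1}(o,e')\le2(2^{b+1}-2)+2$, so it suffices to show that $e'$ is a $(b+1)$-stop.

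Suppose the window of length $(2h+3)\sigma$ ending at $e'$ has least period $p'\in(\tau_b,\sigma]$. Its part after $z$ consists of at most $h$ $b$-pieces, each shorter than $2\sigma$. So the window contains $[z-3\sigma,z]$. By (FW), the least period of $X(z-1-2\sigma,z-1]$ equals both $p$ and $p'$. Hence $X_z=X_{z-p}$, a contradiction. ∎

### Samples

A *sample* for a word $w$ is a nonempty set $T\subseteq[1,|w|]$ of at most $\lambda$ offsets. A position $u$ *matches* the sample if $X_{u+d}=w_d$ for all $d\in T$. The match is *false* if $w$ does not occur at $u$. A *probe* is an interval together with a sample for its word.

For a nonempty set $F$ of binary words of equal length, define its *rank* recursively. The rank is at least 0. It is at least $r+1$ if the letter at some offset splits $F$ into two nonempty sets of rank at least $r$. This is the Littlestone dimension [Li]. It is monotone and at most $\log|F|$.

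The next lemma is a version of the halving argument behind Vishkin's deterministic sampling [Vi].

**Lemma 6.** If $\emptyset\ne F'\subseteq F$ both have rank $r$, then some $w\in F'$ is distinguished from all other members of $F$ by a set of at most $r$ offsets.

*Proof.* If $r=0$, then $F$ is a singleton. Otherwise choose an offset that splits $F'$ into two sets of rank at least $r-1$. One of the two corresponding parts of $F$ has rank exactly $r-1$. Apply induction to that part and its intersection with $F'$. ∎

## 3. Machines and the induction

Let $Q>B$ be prime. A *$Q$-machine* is a deterministic finite-state machine whose transitions may also depend on the current position modulo $Q$, called the *clock*. Its *width* is its number of states, not counting the clock. A $Q$-machine of width $S$ is simulated by a DFA with $QS$ states. Some states may be marked, and the machine *fires* whenever it is in one of them.

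Running machines in parallel multiplies their widths, and running them in succession adds them. They all use the same clock, which is unaffected when a machine is restarted. A machine behaves identically on the same word when its starting position is displaced by a multiple of $Q$. It can be *transplanted* to any other starting position by re-indexing its transition table.

We consider three tasks.

- A **timer** for $[s,e]$ starts at $s$ and, on $X$, first fires at $e$. On any input, we say that it *halts* at its first firing.
- A **test** for $(s,e,o)$, where $s<o\le e$, is a family $(V_\pi)_{\pi\in\mathcal P}$ of machines starting at $s$, with states labelled yes or no. On $X$, all of them say yes at $e$. If $X(s,e]$ is replaced by any word of the same length with a different letter at index $o$, at least half of them say no at $e$.
- An **isolator** for $e$ in an interval $I\ni e$ starts at 0. On $X$, it fires at $e$ and at no other position of $I$.

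A task has *cost at most $S$* if it can be performed with width at most $S$ for all but at most $SK^7$ primes $Q>B$. The machines may depend on $Q$, but **the positions specifying a task never do**.

An interval $[s,e]$ is *$S$-good* if its timer, and its test for each $o\in(s,e]$, have cost at most $S$.

**Proposition 7.** There is an absolute constant $C\ge2$, independent of $\gamma$, such that the following hold for large $n$, for $0\le b\le a$, and for $S_b=Z^{C^b}$.

**(A$_b$)** If $[s,e]\subseteq[0,N]$, $e$ is a $b$-stop and $c_b(s,e)\le L$, then $[s,e]$ is $S_b$-good.

**(B$_b$)** Every interval $J\subseteq[0,N]$ with $c_b(J)\le L$ can be cut into at most $G$ parts. Each part either is a $b$-piece or has an isolator of cost at most $S_b$ for its left endpoint.

Using the clock alone, every interval of length at most $B$ is $O(1)$-good, and its left endpoint can be isolated in it at cost $O(1)$. This proves the case $b=0$.

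**From now on, fix $b<a$ and assume (A$_g$) and (B$_g$) for all $g\le b$.** *Cheap* means of cost $S_b^{O(1)}$, and *good* means $S_b^{O(1)}$-good, with absolute implied constants.

Each construction below runs boundedly many cheap machines in parallel and at most $Z^{O(1)}$ in succession. It discards the exceptional primes of at most $Z^{O(1)}$ earlier tasks, and at most $K^7$ further primes. Since $S_b\ge Z$, its result is again cheap. The constructions are nested to bounded depth, so one constant $C$ suffices.

### Guarded timers

Given a timer for $[s,e]$, a test for $(s,e,o)$ and a prime $\pi\in\mathcal P$, run the timer and $V_\pi$ together while counting elapsed time modulo $\pi$. This *guarded timer* **succeeds** if, when the timer halts, the count is $e-s$ modulo $\pi$ and $V_\pi$ says yes.

On $X$ it succeeds at $e$. Now take an input on which the timer does not halt at $e$, or on which letter $o$ is wrong. The guarded timer then succeeds within $N$ steps for at most half of the primes $\pi$. Indeed, the halting time does not depend on $\pi$. If that time is wrong, the counter detects it for at least half of the primes. If it is right, the test applies.

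### Gluing

**Lemma 8.** Let $s\le s'<o\le e'\le e\le N$. Suppose cheap machines $F,F'$, started at $s$ on $X$, have their last firings in $[s,e]$ at $s'$ and $e'$ respectively. If $(s',e',o)$ has a cheap test, then so does $(s,e,o)$.

*Proof.* Run $F$ and $F'$, and store their last firing positions modulo $\pi$. Restart $V_\pi$ whenever $F$ fires, and store its answer whenever $F'$ fires. Say yes if both machines have fired, both stored positions are correct modulo $\pi$, and the stored answer is yes.

This says yes on $X$. On another input, a missing firing or an incorrect last firing position is detected for at least half of the primes. If both positions are correct, $V_\pi$ was run exactly from $s'$ to $e'$. ∎

A timer that is silenced after halting can serve as $F$ or $F'$.

## 4. Alignment

**Lemma 9.** Let $g\le b$, and let $J\subseteq[0,N]$ satisfy $c_g(J)\le L$. Suppose $J$ contains $m$ non-overlapping probes, no two of which lie in a common $g$-piece.

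Then there are a position $e\in J$, with $e>\min J$ and independent of $Q$, and a cheap machine started at 0. The machine makes *attempts*, one at a time, and fires exactly when an attempt ends successfully. On $X$ it has the following properties.

1. Some attempt contained in $J$ succeeds at $e$.
2. Suppose an attempt starts at $t_0$ and succeeds at $t_1\le N$. Then there are one of the probes $[u,u']$, with $u'\le e$, and a multiple $\Delta$ of $Q$, such that $[u+\Delta,u'+\Delta]\subseteq[t_0,t_1]$ and $u+\Delta$ matches the probe's sample.
3. In (2), if the texts following $u$ and $u+\Delta$ agree for $\min(e-u,\ t_1-u-\Delta)$ letters, then $t_1=e+\Delta$. In particular, $\Delta=0$ implies $t_1=e$.

*Proof.* **Choosing the stages.** Cut $J$ as in (B$_g$). At most $G$ probes straddle a cut, and at most $G$ lie in parts that are $g$-pieces. So some part $[e_0,f]$, in which $e_0$ has a cheap isolator, contains at least
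$$m/G-2\ge k(2h+1)+1$$
probes. Call this isolator the *trigger*.

For $j=1,\dots,k$, let $[u_j,u_j']$ be the first probe starting at or after $e_{j-1}$, and put $e_j=\operatorname{next}_g(u_j')$. The interval $[u_j',e_j]$ consists of at most $h$ $g$-pieces. Each probe that we skip lies in one of these pieces or straddles the right end of one. So at most $2h$ probes are skipped at each step, and $e:=e_k\le f$. By (A$_g$), each $[e_{j-1},e_j]$ is $S_g$-good.

**The machine.** Fix a $Q$ that works for the trigger, the $k$ timers, and the at most $k\lambda$ tests at the sampled letters. Independently for each $j$, choose a uniformly random prime $\pi_j\in\mathcal P$ and a uniformly random sampled letter $o_j$ of the $j$th probe.

The trigger runs at all times. Whenever it fires, any current attempt is abandoned and a new one starts. An attempt has $k$ consecutive stages. Stage $j$ checks that its starting position is $e_{j-1}$ modulo $Q$. It then runs the guarded timer for $(e_{j-1},e_j,o_j)$ with prime $\pi_j$. The attempt succeeds if all its stages do.

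The width is $O(kS_b^4)$. The trigger fires at $e_0$ and nowhere in $(e_0,e]$, so (1) holds for every outcome of the random choices.

**Fixing the random choices.** Consider a possible starting position $t_0\le N$. Running the $k$ timers in succession from $t_0$, without any checks, determines the stage boundaries. These boundaries do not depend on the random choices. Suppose they are all at most $N$.

Call stage $j$ *exact* if it occupies $[e_{j-1}+\Delta,e_j+\Delta]$ for a multiple $\Delta$ of $Q$, and $u_j+\Delta$ matches the whole sample. A stage that is not exact falls into one of three cases.

- Its starting residue is wrong. Then it always fails.
- Its duration is wrong. Then it fails with probability at least $1/2$.
- A sampled letter is wrong. Then it fails with probability at least $1/(2\lambda)$.

So an attempt with no exact stage succeeds with probability at most
$$\left(1-\frac1{2\lambda}\right)^k\le \exp(-\nu)<\frac1{N+1}.$$
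By a union bound over $t_0$, we can fix the choices so that every successful attempt has an exact stage. This proves (2).

An exact stage $j$ ends at $e_j+\Delta$. From then on, the timers behave as in the attempt from (1) for as long as the texts agree. This proves (3). ∎

We call this machine an *aligner*.

## 5. Periodic stretches

Let $g\le b$ and $\sigma=\tau_{g+1}$. A *$g$-run* is an interval $[s,z-1]$ of length at least $2\sigma$, with least period $p\in(\tau_g,\sigma]$, such that $X_z\ne X_{z-p}$. It need not be maximal on the left. Note that $p\ge K^g=\sigma/K$.

Every $g$-piece inside a $g$-run is shorter than $2\sigma$. Two facts follow for runs in $[0,N]$.

**(R1)** If $[o,o+2h\sigma]$ lies in the run, then $\operatorname{next}_g(o)<o+2h\sigma$, by Lemma 5.

**(R2)** Let $w$ be a factor of the run of length $2\sigma$, and let $J$ be a subinterval of the run of length $3m\sigma$. Then $J$ contains $m$ non-overlapping occurrences of $w$. None lies in a $g$-piece, and $c_g(J)\le3mK\le L$. So Lemma 9 applies to these occurrences with any sample for $w$.

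**Lemma 10 (finding the phase).** Let $J$ be a subinterval of length $3m\sigma$ of a $g$-run $[s,z-1]\subseteq[0,N]$. There are $e\in J$, independent of $Q$, and a cheap machine started at $s$ with the following property. On $X$, its firings in $[s,z-1]$ form an arithmetic progression containing $e$, and they are all congruent to $e$ modulo $pQ$.

*Proof.* Apply Lemma 6 with $F'=F$ the set of factors of the run of length $2\sigma$. This gives a factor $w$ and a sample that distinguishes it from the others. By Lemma 4(1) and periodicity, all occurrences of $w$ inside the run are congruent modulo $p$.

Take the aligner from (R2), and discard the primes $Q$ dividing $p$. Start the aligner at $s$ in the state that it reaches there on $X$. At most one subsequent firing comes from an attempt begun before $s$. Such a firing is the first, and one extra bit suppresses it.

For every other successful attempt in the run, Lemma 9(2) gives $pQ\mid\Delta$. Lemma 9(3) then shows that the firing is at $e+\Delta$.

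Finally, keep only the state reached at $e$ as a firing state. If $t<t'$ are the first two firings, then the state, the clock and the phase of the text are the same at both. So the firings repeat with period $t'-t$ until the run ends. ∎

**Lemma 11 (a switch).** Let $[s,z-1]$ be a $g$-run with $e'=\operatorname{next}_g(z)\le N$. Suppose $s+(2h+1)\sigma\le e<z$ and $z-e\le10m\sigma$. There is a cheap machine started at $e$ that behaves as follows.

- On $X$, it halts at $e'$ with the answer *break*.
- On the $p$-periodic continuation of the run, it halts before $z+2h\sigma$ with the answer *continue*.

*Proof.* Choose a multiple $r$ of $p$ with $2h\sigma<r\le(2h+1)\sigma$, and put $f=\operatorname{next}_g(z-r)$. By (R1), $f+r<z+2h\sigma$, and $[e-r,f]$ lies in the run. Both $[e,e']$ and $[e-r,f]$ have $c_g\le(10m+2h)K+h\le L$, so (A$_g$) applies to them.

Run two guarded timers in parallel. The first is for $(e,e',z)$. The second is for $(e-r,f,z-r)$, transplanted to start at $e$. The first succeeds on $X$ at $e'$, and the second succeeds on the periodic continuation at $f+r$.

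The two inputs differ at index $z$. So we can choose the prime of each guarded timer so that it does not succeed on the other input within $N$ steps. Halt when one of them succeeds, and answer accordingly. ∎

**Lemma 12 (crossing a piece).** Let $[s,u]$ be a $(b+1)$-piece with $\operatorname{next}_{b+1}(u)\le N$. Then $[s,e']$ is good for some $e'\in[u,\operatorname{next}_{b+1}(u)]$.

*Proof.* If $c_b(s,u)\le L-h$, take $e'=\operatorname{next}_b(u)$ and use (A$_b$).

Otherwise put $\sigma=\tau_{b+1}$. Then $u-s>(L-h)K^b\ge20m\sigma$, and $[s,u]$ extends to a $b$-run $[s,z-1]$ with least period $p$. By (FW), no position of $[u,z-1]$ is a $(b+1)$-stop. Hence
$$e':=\operatorname{next}_b(z)\le\operatorname{next}_{b+1}(u).$$

**The timer.** Choose any $q\in[z-7m\sigma,z-1]$. Lemma 10 with $J=[q-3m\sigma,q]$ gives a position $e$ and a phase machine. Run that machine from $s$. Whenever it fires and no switch is running, launch the switch of Lemma 11 for $e$. Halt when a switch answers *break*.

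All launches before $e$ are at positions congruent to $e$ modulo $pQ$, and $pQ>12m\sigma$. Each such switch therefore reads periodic text and answers *continue* before the next firing. The switch launched at $e$ answers *break* at $e'$.

This is a cheap timer for $[s,e']$. Its launch signal is a cheap machine whose last firing in $[s,e']$ is at $e$.

**The tests.** Let $o\in(s,e']$.

*Case 1: $o\le s+3m\sigma$.* By (R1) and (A$_b$), the interval $[s,\operatorname{next}_b(o)]$ is good and lies in the run. Apply Lemma 8.

*Case 2: $o\ge z-6m\sigma$.* Take $q=\min(o,z)-1$, so that $e<o$. By (A$_b$), $[e,e']$ is good. Apply Lemma 8 with the launch signal and the timer.

*Case 3: $s+3m\sigma<o<z-6m\sigma$.* Take $q=z-1$. Then $f:=\operatorname{next}_b(o)\le e$ by (R1). By Lemma 8, with the launch signal as $F'$, it suffices to construct a test for $(s,e,o)$.

Apply Lemma 10 again, with $J=[o-1-3m\sigma,o-1]$. This gives a position $e_1<o$ and a machine $\Phi$. On $X$, its firings in $[s,e]$ form a progression $t_0<\dots<t_r$ containing $e_1$. The interval $[e_1,f]$ is good by (A$_b$), and it is shorter than $pQ$.

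The test with prime $\pi$ runs $\Phi$ and makes the following checks.

- $\Phi$ fires at least once. Its first firing position, each gap between firings, and its last firing position have the values they have on $X$, modulo $\pi$. All gaps on $X$ are equal, so this needs only boundedly many counters. If $r=0$, the test forbids a second firing.
- At each firing, the guarded timer for $(e_1,f,o)$ with prime $\pi$ is restarted. It must succeed before the next firing, if there is one. If $e_1=t_r$, the last one must also have succeeded by the end.

By periodicity, all checks pass on $X$.

Consider an input with a wrong letter at $o$. If $\Phi$ has a different set of firings, the first check fails for at least half of the primes. Otherwise the guarded timer launched at $e_1$ is required to succeed, and it does so for at most half of the primes. ∎

## 6. Finding a position that can be isolated

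The next lemma finds, in any long enough chain of nested intervals, a position near one interval that can be isolated in the preceding one. It will give both (A$_{b+1}$) and (B$_{b+1}$).

**Lemma 13.** Let $[0,N]\supseteq I_0\supseteq\dots\supseteq I_H$, where $I_j=[\alpha_j,\beta_j]$. Suppose that
$$c_{b+1}(I_0)\le L,\qquad \beta_H-\alpha_H\ge B,\qquad c_{b+1}(\beta_{j+1},\beta_j)\ge h+3\quad(j<H).$$
Then there are $j<H$, $t\in I_{j+1}$ and $e\in I_j$ such that $t<e$, $c_{b+1}(t,e)\le h+2$, and $e$ has a cheap isolator in $I_j$.

*Proof.* We begin with two observations.

First, if $t\in I_{j+1}$, $t<e$ and $c_{b+1}(t,e)\le h+2$, then $e\in I_j$ automatically.

Second, it suffices to find a cheap machine that fires at $e$ and at most twice more in $I_j$. Counting its firings modulo 3 then gives an isolator.

For $1\le i\le b+1$, call a word $w$ of length $2\tau_i$ *rare in $I$* if

- $\operatorname{per}(w)>\tau_{i-1}$;
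- $w$ has a sample of at most $\lambda-1$ offsets with at most $B$ false matches in $I$;
- $w$ has at most $B$ terminal occurrences in $I$.

Matches and occurrences are counted by their starting positions. For $j<H$, put
$$R_{i,j}=\{t\in I_{j+1}: X(t,t+2\tau_i]\text{ is rare in }I_j\}.$$
Let $\theta=26mKLZ$, so that $aH\theta\le B$.

We prove the conclusion in two cases, and then show that one of them must occur.

### Case I: a rare word starts a long run

Suppose that for some $t\in R_{i,j}$, the first terminal occurrence $t'\ge t$ of $w=X(t,t+2\tau_i]$ satisfies $t'-t\ge10m\tau_i$.

Put $g=i-1$, $\sigma=\tau_i$ and $p=\operatorname{per}(w)$. By Lemma 4, $[t,t'+2\sigma]$ extends to a $g$-run $[t,z-1]$. Let $e'=\operatorname{next}_g(z)$. Then $c_{b+1}(t,e')\le h+2$, so $e'\in I_j$. We will isolate $e'$.

Apply (R2) with $J=[z-1-3m\sigma,z-1]$ and the sample from the definition of rarity. This gives an aligner and a position $e\in J$. Call a position $v\in I_j$ *suspect* if it is of one of the following kinds.

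1. It is a false match. There are at most $B$ of these.
2. It is an occurrence of $w$, and $X(v,v+10m\sigma]$ does not have period $p$. Then $v$ is at most $10m\sigma$ before either $\beta_j$ or a terminal occurrence in $I_j$. Occurrences are at least $p\ge\sigma/K$ apart, so there are at most $(B+1)(10mK+1)$ of these.
3. It is an occurrence of $w$ with $[v,v+2\sigma]\subseteq[e,e']$. Such an occurrence straddles a cut in a partition of $[e,e']$ into at most $L$ $g$-pieces. So there are at most $L(2K+1)$ of these.

There are at most $K^6$ suspect positions, and they do not depend on $Q$. Discard every $Q$ that divides a nonzero difference between a suspect position and the left endpoint of a probe. This discards at most $m\nu K^6\le K^7$ primes.

Run the aligner from 0. At each of its firings, restart the switch of Lemma 11 for $e$. Fire when the switch answers *break*.

Consider a successful attempt contained in $I_j$, with $u$ and $\Delta$ as in Lemma 9(2). If $\Delta=0$, it ends at $e$. If $\Delta\ne0$, then $u+\Delta$ is not suspect. So $w$ occurs there, and period $p$ persists for $10m\sigma$ letters. By Lemma 9(3), the attempt ends at $e+\Delta$. The switch launched there reads the periodic continuation for as long as it runs, and does not answer *break*.

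The aligner does not fire in $(e,e']$. Such an attempt would lie in $[e,e']$, making $u+\Delta$ suspect. That would force $\Delta=0$, although $u<e$. Hence the switch launched at $e$ is not interrupted, and our machine fires at $e'$.

At most two other firings in $I_j$ are possible. One may come from a switch launched before $\alpha_j$, and one from an attempt begun before $\alpha_j$. So $e'$ has a cheap isolator in $I_j$.

### Case II: there are many rare words

Suppose that Case I does not occur, and that some $R_{i,j}$ contains more than $\theta$ positions that are pairwise at least $K^{i-1}$ apart.

Call a probe *scarce* if it has length $3\tau_i$, its word has no period at most $\tau_i$, and its sample has at most $2B$ matches in $I_j$. This depends only on the word and the sample.

Each $t\in R_{i,j}$ yields a scarce probe inside $[t,t+13m\tau_i]$. To obtain it, move to the first terminal occurrence of the rare word and add the offset from Lemma 4(3) to the sample. Every match of the enlarged sample is then a false match of the old one or a terminal occurrence.

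Take every $(13mK)$th of the given positions, and drop the last one taken. This gives at least $2LZ$ non-overlapping scarce probes inside $I_{j+1}$. Since $c_{b+1}(I_{j+1})\le L$, some $(b+1)$-piece in $I_{j+1}$ contains at least $Z\ge m^{b+1}$ of them.

Let $g\ge0$ be least such that some $(g+1)$-piece in $I_{j+1}$ contains $m^{g+1}$ non-overlapping scarce probes. Then $g\le b$. Also $g\ge i\ge1$, since no scarce probe lies in an $i$-piece.

Working from left to right, slide these probes left by multiples of the least period of the piece, until every gap between consecutive probes is less than that period. Their words do not change. They now lie in a subinterval $J$ of the piece of length at most $2Z\tau_{g+1}$. Thus $c_g(J)\le2ZK\le L$.

Keep every $m^g$th probe. This leaves $m$ probes. By the minimality of $g$, no two of them lie in a common $g$-piece. Lemma 9 gives an aligner and a position $e\in J$.

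For each probe, discard every $Q$ that divides a nonzero difference between its left endpoint and one of its matches in $I_j$. This discards at most $2Bm\nu\le K^7$ primes. Every successful attempt contained in $I_j$ now has $\Delta=0$ and ends at $e$. At most one other attempt ends in $I_j$. So the conclusion holds with $t=\min J$.

### One of the two cases occurs

Suppose that neither does. For $i=0,\dots,b+1$, we construct a word $w_i$ of length $2\tau_i$ and a range $j_0,\dots,j_1$ of at least $(2\nu)^{a-i}$ consecutive indices such that:

**(a)** some set of at most $i\nu$ offsets of $w_i$ has at most $iH\theta$ false matches in $I_{j_0}$;

**(b)** $w_i$ has more than $B$ terminal occurrences in $I_{j_1}$.

For $i=0$, take the empty word, no offsets, and the range $0,\dots,H$.

Suppose that $w_i$ is constructed and $i\le b$. Its terminal occurrences are at least $K^i$ apart. Since Case II fails, at most $H\theta$ of them lie in $\bigcup_jR_{i+1,j}$. Let $U$ be the set of the others. By (b), the sets
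$$F_j=\{X(t,t+2\tau_{i+1}]:t\in U\cap I_j\}\qquad(j_0\le j\le j_1)$$
are nonempty. They are nested, and their ranks lie in $\{0,\dots,\nu-1\}$. So the rank is constant on some range $j_0',\dots,j_1'+1$ of at least $2(2\nu)^{a-i-1}$ indices. Our new range is $j_0',\dots,j_1'$, which is long enough.

By Lemma 6, there is $t\in U\cap I_{j_1'+1}$ such that
$$w_{i+1}:=X(t,t+2\tau_{i+1}]$$
is distinguished from the rest of $F_{j_0'}$ by at most $\nu-1$ offsets. Add the offsets from (a) and the offset given by Lemma 4(3) for the terminal occurrence $t$ of $w_i$. If $i=0$, use offset 1 for the latter. There are at most $(i+1)\nu$ offsets in total.

A false match in $I_{j_0'}$ is either an old false match or a terminal occurrence of $w_i$ outside $U$. So there are at most $(i+1)H\theta\le B$ false matches. This proves (a).

We have $\operatorname{per}(w_{i+1})>\tau_i$, trivially for $i=0$ and by Lemma 4(3) otherwise. So $w_{i+1}$ satisfies the first two conditions for rarity in $I_{j_1'}$. It is not rare there, because $t\in I_{j_1'+1}$ but $t\notin R_{i+1,j_1'}$. Hence the third condition fails. This proves (b).

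Finally, put $\sigma=\tau_{b+1}$ and cut $I_0$ into at most $L$ $(b+1)$-pieces. By Lemma 4(3), for each terminal occurrence $t\in I_0$ of $w_{b+1}$, the right endpoint of some piece lies in $[t,t+3\sigma)$. These occurrences are more than $\sigma$ apart, so there are at most $3L<B$ of them. This contradicts (b). ∎

## 7. Completing the proof

Fix $S'=S_b^{O(1)}$, with $S'\ge Z$, that bounds the cost in Lemma 13.

### Proof of (B$_{b+1}$)

Call an interval *admissible* if it is a $(b+1)$-piece, or if its left endpoint can be isolated in it at cost at most $S'$.

Let $J=[\alpha,\beta]$ satisfy $c_{b+1}(J)\le L$. For $0\le j\le H$, let $\beta_j$ be the least position in $J$ such that $[\beta_j,\beta]$ can be cut into at most $j(h+4)$ admissible intervals.

If $\beta_H-\alpha\le B$, then $[\alpha,\beta_H]$ is admissible too, and we have at most $G$ parts.

Suppose instead that $\beta_H-\alpha>B$. Minimality gives $c_{b+1}(\beta_{j+1},\beta_j)\ge h+4$, since a single letter is admissible. So Lemma 13 applies to $I_j=[\alpha,\beta_j]$. It gives $j<H$ and $t\le\beta_{j+1}$ such that $[t,\beta_j]$ can be cut into at most $h+3$ admissible intervals. Minimality forces $t=\beta_{j+1}>\alpha$. Adding one more letter on the left then contradicts minimality.

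### Proof of (A$_{b+1}$)

**Claim.** If $[s,u]\subseteq[0,N]$ and $c_{b+1}(s,u)\le L$, there is $s'\in[s,u]$ such that $[s,s']$ has a cheap timer and $c_{b+1}(s',u)\le H(h+3)$.

If $c_{b+1}(s,u)\le H(h+3)$, take $s'=s$. Otherwise choose
$$u=\beta_0>\beta_1>\dots>\beta_H\ge s\quad\text{with}\quad c_{b+1}(\beta_{j+1},\beta_j)=h+3.$$
Let $\alpha_j$ be the furthest position of $[s,u]$ that can be reached from $s$ by at most $j$ consecutive timers, each of cost at most $S'$.

Suppose that $\alpha_H<\beta_H-B$. Then Lemma 13 applies to $I_j=[\alpha_j,\beta_j]$. It gives a position $e>\alpha_{j+1}$ with an isolator in $I_j$ of cost at most $S'$. Start this isolator at $\alpha_j$, in the state that it reaches there on $X$. It is a timer for $[\alpha_j,e]$, which contradicts the definition of $\alpha_{j+1}$.

So $\alpha_H\ge\beta_H-B$. At most one further timer, using only the clock, reaches $s'=\max(\alpha_H,\beta_H)$. This proves the claim.

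Now let $[s,e]$ be as in (A$_{b+1}$), and let $o\in(s,e]$. The claim with $u=o-1$ gives a position $s_1<o$.

While $s_i<o$, let $u_i\le o$ be maximal such that $[s_i,u_i]$ is a $(b+1)$-piece. Lemma 12 gives a good interval $[s_i,s_{i+1}]$ with $u_i\le s_{i+1}\le e$. The upper bound holds because $e$ is a $(b+1)$-stop.

Each step either reaches $o$ or reduces $c_{b+1}(\cdot,o)$. So after at most $H(h+3)+1$ steps we have
$$s_i<o\le s_{i+1}\le e.$$
Running the timers in succession gives cheap timers for $[s,s_i]$ and $[s,s_{i+1}]$. One application of Lemma 8 gives a cheap test for $(s,e,o)$. Taking $o=e$ also gives a cheap timer for $[s,e]$.

This completes the proof of Proposition 7. ∎

### Proof of Theorem 2

Set $\gamma=1/(2\log C)$. Then $C^a\le\sqrt{\log n}$, so
$$\log S_a=O\big(\sqrt{\log n}\,(\log\log n)^3\big)=o(\log K).$$
Hence $S_a\le K$ for large $n$.

Let $e=\operatorname{next}_a(n)$. Since $\tau_a\ge n$, we have $c_a(0,e)\le h+1\le L$. The text after position $n$ is cube-free, so its $a$-pieces are shorter than $3\tau_a$. As $\tau_a\le2^an$, it follows that $e\le n+3h2^an\le N$.

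By (A$_a$), the test for $(0,e,o)$ has cost at most $K$, so at most $K^8$ primes $Q>B$ are exceptional. By Chebyshev's estimate, there are more than $K^8$ primes in $(B,K^9]$. Choose one that is not exceptional. The $2\nu$ machines of the test become DFAs with at most
$$K^{10}=n^{O(1/\log\log n)}$$
states.

In each DFA, make the state reached on $x$ the only accepting state. If a DFA accepts $y\in\{0,1\}^n$, then it reaches the same state on $y\,X(n,e]$ as on $X(0,e]$, so the corresponding test machine says yes. When $y_o\ne x_o$, this happens for at most half of the machines. This proves Theorem 2, and with it Theorem 1 and Corollary 3. ∎
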